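\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[letterpaper,margin=2.45cm]{geometry}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Cas}{\mathcal{C}}
\newcommand{\JJ}{\mathcal{J}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\av}{av}
\DeclareMathOperator{\Ent}{Ent}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title{Continuity of the Curie Transition for Quantum Heisenberg Ferromagnets with a Power-Law Tail}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the quantum Heisenberg ferromagnet on $\Z^d$, $d\geq3$, for any spin, with summable couplings that are bounded below by some inverse power of the distance. An example is the nearest-neighbor coupling plus a power-law tail of arbitrarily small strength and arbitrarily large exponent. We prove that the spontaneous magnetization is positive at low temperature and is continuous at every temperature. In particular, it vanishes at the Curie point.

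\vspace{8pt}
\noindent{\small\bf Keywords:} Heisenberg model, quantum spin systems, spontaneous magnetization, continuous phase transition, Lee--Yang theorem, spin waves.
\end{abstract}

\section{Introduction}

This article shows that a large class of quantum Heisenberg ferromagnets, in three or more dimensions, lose their magnetization continuously at the Curie point.

The mechanism is the following. Let $m(h)$ be the magnetization in a small field $h$. Suppose that $m$ is positive and hardly changes when the field is lowered from $h$ to a fixed power $h^K$. We prove that it then hardly changes when the field is lowered all the way to $0$. The hypothesis involves only two positive fields, so it survives a small change of temperature. Hence the spontaneous magnetization cannot jump.

The couplings are assumed to be summable and to satisfy $J(x)\geq c|x|^{-\alpha}$ for some $c>0$ and some finite $\alpha$. This covers every summable power law. It also covers the nearest-neighbor coupling plus $\varepsilon|x|^{-\alpha}$, for any $\varepsilon>0$ and any $\alpha>d$. For $\alpha>d+2$ these models are expected to have the critical behavior of the nearest-neighbor model. Couplings of strictly finite range are \emph{not} covered; see Remark~\ref{rem:scope}.

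\subsection*{Discussion}

Nachtergaele, Spitzer and Starr \cite{NSS} proved ferromagnetic ordering of energy levels for a fixed number of spin deviations on large boxes, by justifying the spin wave picture at the bottom of the spectrum. Correggi, Giuliani and Seiringer \cite{CGS} justified that picture for the free energy. Behind both papers was the problem of proving a phase transition \cite{Lieb}. The method of Dyson, Lieb and Simon \cite{DLS} does not apply, since the quantum ferromagnet is not reflection positive \cite{Speer}.

Three recent preprints of OpenAI establish spontaneous magnetization \cite{OA1}, Bloch's law for finite-range couplings \cite{OA2}, and the distribution of the magnetization at zero field \cite{OA3}. All three concern low temperatures. We know of no published result on the nature of the transition for this model on $\Z^d$. On the complete graph it is continuous, by the exact solutions of T\'oth and Penrose \cite{Toth,Penrose}.

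For the three-dimensional Ising model, continuity is a theorem of Aizenman, Duminil-Copin and Sidoravicius \cite{ADS}. Their proof uses the infrared bound, random currents and monotonicity in the couplings. We have none of these tools. For the classical XY model the question is listed as open in \cite{DL}. Continuity does not follow from a continuous symmetry alone \cite{vES}. Nor does it follow from the Lee--Yang theorem alone, as the jump in the Ising chain with couplings $|x|^{-2}$ shows \cite{ACCN}. Our proof combines the two.

Several ingredients have precedents. The Lee--Yang theorem for this model is due to Asano, and to Suzuki and Fisher \cite{Asano,SF}; for cones of complex vector fields see also \cite{LS}. Its use for Gaussian moment bounds goes back to Newman \cite{Newman}. Two ideas in Steps I and II appear, at low temperature, in \cite{OA3}. One is to control differences of nested block spins by test fields with zero block sums, in an auxiliary uniform field. The other is to subtract the square of a block spin from the Boltzmann exponent and use analyticity in the field. In \cite{OA3} the required stiffness estimate comes from a low-temperature analysis of random loops. Here it comes from a differential inequality (Step III), which is valid at any temperature. This inequality, the quantitative form of Step II, and the resulting criterion are the main new points. We do not use the results of \cite{OA1,OA2,OA3}.

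\section{Set-up and statement of the main result}

Fix $d\geq3$ and a spin $s\in\{\frac12,1,\frac32,\dots\}$. Let $\Lambda=(\Z/L\Z)^d$, where $L$ is a power of two. At each site let
\[
\sigma_x=(X_x,Y_x,Z_x)=s^{-1}\big(S_x^{(1)},S_x^{(2)},S_x^{(3)}\big)
\]
be the normalized spin matrices. In the standard basis $X_x,Z_x$ are real and symmetric, while $Y_x$ is imaginary and antisymmetric. For lattice points and wave vectors, $|\cdot|$ is the supremum norm.

\begin{definition}
For $\alpha>d$ and $a\geq1$, let $\JJ(\alpha,a)$ be the set of even functions $J$ on $\Z^d\setminus\{0\}$ with
\[
\|J\|:=\sum_x|J(x)|\leq a\qquad\text{and}\qquad J(x)\geq a^{-1}|x|^{-\alpha}\ \text{ for all }x\neq0 .
\]
\end{definition}

Let $J_L$ be the periodization of $J$. We absorb the inverse temperature into the couplings and the field, and set
\[
H=-\sum_{\{x,y\}\subset\Lambda,\ x\neq y}J_L(x-y)\,\sigma_x\cdot\sigma_y,\qquad
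p(J,h)=\lim_{L\to\infty}\frac1{|\Lambda|}\log\frac{\tr e^{-H+h\sum_xZ_x}}{\tr e^{-H}} .
\]
The limit exists, is convex and even in $h$, and is Lipschitz in $J$ for the norm $\|\cdot\|$; see \cite{Simon}. By the Lee--Yang theorem it is analytic in $h>0$. For $h>0$, convexity then shows that $m(J,h)=\partial_hp(J,h)$ is the limit of the finite-volume magnetizations and is continuous in $J$. The \emph{spontaneous magnetization} is
\[
m^*(J)=\lim_{h\downarrow0}m(J,h)=\inf_{h>0}m(J,h)\in[0,1].
\]
Let $\beta_c=\inf\{\beta>0:m^*(\beta J)>0\}$. Uniqueness of the equilibrium state at high temperature gives $\beta_c>0$; see \cite[Section 6.2]{BR}.

\begin{theorem}[Main Result]\label{thm:main}
Let $d\geq3$, $\alpha>d$ and $a\geq1$, and let the spin be arbitrary.
\begin{itemize}
\item[(a)] The function $m^*$ is continuous on $\JJ(\alpha,a)$ for the norm $\|\cdot\|$.
\item[(b)] For $J\in\JJ(\alpha,a)$ we have $m^*(\beta J)\to1$ as $\beta\to\infty$.
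\end{itemize}
Consequently, for every $J\in\JJ(\alpha,a)$, the function $\beta\mapsto m^*(\beta J)$ is continuous on $(0,\infty)$, and
\[
0<\beta_c<\infty,\qquad m^*(\beta_cJ)=0 .
\]
\end{theorem}

Both parts follow from one criterion.

\begin{theorem}\label{thm:criterion}
For each $\mu>0$ there are $K>1$ and $\varepsilon_0,h_0\in(0,1)$, depending only on $d,s,\alpha,\mu$, with the following property. Suppose that $J\in\JJ(\alpha,a)$, $0<h\leq\min\{h_0,1/a\}$, and
\[
m(J,h)\geq2\mu,\qquad m(J,h)-m(J,h^K)\leq\varepsilon_0 .
\]
Then
\begin{equation}\label{eq:criterion}
m(J,h)-m^*(J)\leq2\big(m(J,h)-m(J,h^K)\big)+2h^{1/30}.
\end{equation}
\end{theorem}

\begin{remark}\label{rem:scope}
The tail of $J$ is needed in only one place. In Section~\ref{sec:II} we subtract a weak interaction of range $r$, and the couplings must stay nonnegative. We have not been able to avoid this for couplings of finite range. Also, the theorem shows that $\{\beta:m^*(\beta J)>0\}$ is open, but we do not claim that it is an interval.
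\end{remark}

\subsection{Outline for the rest of the paper}

Section~\ref{sec:steps} states three key steps, and Section~\ref{sec:conditional} deduces both theorems from them. Section~\ref{sec:LY} collects consequences of the Lee--Yang theorem. The key steps are proved in Sections~\ref{sec:I}--\ref{sec:III}. The appendix proves the version of the Lee--Yang theorem that we need.

\section{The three key steps of the proof}\label{sec:steps}

The key steps concern a fixed torus. We always assume that $L$ is at least the reciprocal of the smallest field under discussion. Fix $\mu\in(0,1)$ and put $\theta=10^{-5}\mu$. Positive constants $c,C$ may change from line to line. They depend only on $d,s,\alpha,\mu$ and on any indicated subscripts. In particular they do not depend on $L$ or $a$.

Write $\av$ for an average. For a state $\rho$ with von Neumann entropy $\Ent(\rho)$, define
\[
M(\rho)=\av_x\rho(Z_x),\qquad F(\rho)=|\Lambda|^{-1}\big(\rho(H)-\Ent(\rho)+\log\tr e^{-H}\big).
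\]
The Gibbs variational principle says that, for self-adjoint $V$,
\begin{equation}\label{eq:var}
\rho(V)-F(\rho)\leq p[V]:=\frac1{|\Lambda|}\log\frac{\tr e^{-H+|\Lambda|V}}{\tr e^{-H}},
\end{equation}
with equality for the corresponding Gibbs state. If $V=\av_xb_x\cdot\sigma_x$ with $b_x\in\R^3$, then $p[V]\geq0$, as one sees by inserting the zero-field state. Hence
\begin{equation}\label{eq:F}
F(\rho)\leq\max_x|b_x|\quad\text{for the Gibbs state $\rho$ in the field }(b_x).
\end{equation}
We write $\omega_h$, $p(h)$ and $m(h)=M(\omega_h)$ for the Gibbs state, pressure and magnetization on $\Lambda$ in the uniform field $he_3$.

A \emph{scale} is a power of two $r$ with $2\leq r\leq L$. The $r$-\emph{blocks} are the cubes of the standard partition of $\Lambda$ into cubes of side $r$. For a block $B$ let $\sigma_B=(X_B,Y_B,Z_B)=\av_{x\in B}\sigma_x$. Put
\[
\Cas_r=\av_B\,\sigma_B\cdot\sigma_B,\qquad v_r(h)=\omega_h(Y_B^2).
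\]
Thus $\Cas_r$ is the mean normalized Casimir operator of the $r$-blocks. Lemma~\ref{lem:gauss} will show that
\begin{equation}\label{eq:cas}
\omega_h(\Cas_r)\leq m(h)^2+3v_r(h).
\end{equation}

Let $G_h(x-y)$ be the second derivative of the logarithm of the partition function with respect to the $X$-components of the fields at $x$ and $y$, evaluated at the uniform field $he_3$. The $Y$-components give the same function. For $k\in(2\pi/L)\Z^d\cap(-\pi,\pi]^d$ define
\[
\nu_h(k)=h\sum_xG_h(x)\cos(k\cdot x),\qquad \delta(h)=\max\{\nu_h(k):|k|\geq h^{3/8}\}.
\]
We will see that $0\leq\nu_h(k)\leq m(h)$. For short-range couplings, spin wave theory predicts $\nu_h(k)\approx mh/(h+c|k|^2)$ in the ordered phase, so that $\delta(h)$ should be small. The exponent $3/8$ is chosen between $1/d$ and $1/2$. This is the reason for assuming $d\geq3$.

\subsection{Step I: Stiffness controls the transverse fluctuations}

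\begin{proposition}\label{prop:I}
Let $N\geq1$, let $r$ be a scale with $\|J\|\leq r^3$, and let $r^{-N}\leq h\leq1$. Suppose that $\Delta\geq r^{-1/30}$ and $\delta\in[0,1]$ satisfy
\[
m(r^{-2})-m(h)\leq\Delta,\qquad \delta(g)\leq\delta\ \text{ whenever }h\leq g\leq r^{-2}.
\]
Then $v_r(h)\leq C_N(\delta+\Delta^{1/3})\Delta$.
\end{proposition}

The choice $\delta=1$ is always allowed. Since $v_r\leq1$, it gives $v_r(h)\leq C_N\Delta$.

\subsection{Step II: Rigidity of the block spin}

Part (a) below says that no state of nearly minimal free energy has short block spins. Part (b) says that the magnetization can hardly decrease unless there are transverse fluctuations.

\begin{proposition}\label{prop:II}
Let $J\in\JJ(\alpha,a)$, let $r\geq a$ be a scale, and put $\gamma=r^{-\alpha}$. Suppose that $\Delta\in(0,1]$ and
\[
0<g\leq\Delta^2\gamma,\qquad m(g)\geq\mu,\qquad m(\gamma)-m(g)\leq\Delta,\qquad v_r(g)\leq\Delta .
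\]
\begin{itemize}
\item[(a)] Every state $\rho$ with $F(\rho)\leq2g$ satisfies $\rho(\Cas_r)\geq m(g)^2-\theta\big(m(g)-M(\rho)\big)-C\Delta^c$.
\item[(b)] Let $\kappa\in(0,1]$ and $g\leq g'\leq\Delta^2\gamma$. If $v_r(g)$ and $v_r(g')$ are at most $\Delta^{1+\kappa}$, then
$m(g')-m(g)\leq C_\kappa\Delta^{1+\kappa/4}$.
\end{itemize}
\end{proposition}

\subsection{Step III: Rigidity implies stiffness}

\begin{definition}
A field $h$ is $\varepsilon$-rigid if there is a scale $r\geq1/\varepsilon$ such that $v_r(h)\leq\varepsilon$ and
\begin{equation}\label{eq:rigid}
\rho(\Cas_r)\geq m(h)^2-\theta\big(m(h)-M(\rho)\big)-\varepsilon\quad\text{for all states $\rho$ with }F(\rho)\leq2h .
\end{equation}
\end{definition}

\begin{proposition}\label{prop:III}
Let $0<g<1$. Suppose that $m(g)\geq\mu$, that $m(g^{1/100})-m(g)\leq\varepsilon$, and that every field in $[g,g^{1/100}]$ is $\varepsilon$-rigid. Then $\delta(g)\leq C(\varepsilon^{1/2}+g^c)$.
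\end{proposition}

\section{Conditional proof of the main theorem}\label{sec:conditional}

Let $K=2^q$ be the smallest power of two with $K\geq400\alpha^2$. The three steps combine into a superlinear estimate.

\begin{lemma}\label{lem:improve}
Let $J\in\JJ(\alpha,a)$, $0<h\leq1/a$ and $m(J,h^K)\geq\mu$. Put $\Delta=m(J,h)-m(J,h^K)+h^{1/30}$. Then
\[
m(J,h^{K/2})-m(J,h^K)\leq C\Delta^{1+c}.
\]
\end{lemma}

\begin{proof}
It suffices to prove this on large tori, with $\mu/2$ in place of $\mu$. We may assume that $\Delta$, and therefore $h$, is smaller than a suitable constant.

First let $g\in[h^K,h^{2\alpha}]$, and let $r$ be the smallest scale with $r\geq g^{-1/(2\alpha)}$. Then $r\geq1/h\geq a$, both $r^{-2}$ and $r^{-\alpha}$ are at most $h$, and $gr^\alpha\leq2^\alpha g^{1/2}\leq\Delta^2$. Proposition~\ref{prop:I}, with $N=2\alpha$ and $\delta=1$, gives $v_r(g)\leq C\Delta$. Proposition~\ref{prop:II}(a), with $C\Delta$ in place of $\Delta$, shows that $g$ is $C\Delta^c$-rigid. Hence, by Proposition~\ref{prop:III},
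\begin{equation}\label{eq:deltasmall}
\delta(g)\leq C\Delta^c\quad\text{for all }g\in[h^K,h^{200\alpha}].
\end{equation}

Now let $r$ be the smallest scale with $r\geq h^{-100\alpha}$. Then $r^{-2}\leq h^{200\alpha}$, so \eqref{eq:deltasmall} can be used in Proposition~\ref{prop:I}, with $N=K$. For a constant $\kappa\in(0,1]$ this gives
\[
v_r(g)\leq C\Delta^{1+2\kappa}\leq\Delta^{1+\kappa}\quad\text{for }g\in[h^K,h^{K/2}].
\]
Moreover $h^{K/2}r^\alpha\leq2^\alpha h^{100\alpha^2}\leq\Delta^2$. Apply Proposition~\ref{prop:II}(b) with $g=h^K$ and $g'=h^{K/2}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:criterion}]
In this proof $m(\cdot)$ means $m(J,\cdot)$. With the constants of Lemma~\ref{lem:improve}, choose $\varepsilon_0\leq\mu/4$ so that $C(5\varepsilon_0)^c\leq1/(2q)$. Define $h_0$ by $h_0^{1/30}=\varepsilon_0/2$.

Suppose that $0<g\leq h^K$ and $m(h)-m(g)\leq4\varepsilon_0$. Put $g_j=g^{2^{-j}}$, and let $n$ be the first index with $g_n>h^K$. For $j<n$ we have $g_{j+q}\leq h$. Lemma~\ref{lem:improve}, applied at the field $g_{j+q}$, gives
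\[
m(g_{j+1})-m(g_j)\leq\frac1{2q}\Big(m(g_{j+q})-m(g_j)+g_{j+q}^{1/30}\Big).
\]
Sum over $j<n$. On the right each increment $m(g_{i+1})-m(g_i)$ occurs at most $q$ times, and $\sum_{j<n}g_{j+q}^{1/30}\leq2h^{1/30}$. Therefore $m(h^K)-m(g)\leq\frac12(m(h)-m(g))+h^{1/30}$, that is,
\begin{equation}\label{eq:boot}
m(h)-m(g)\leq2\big(m(h)-m(h^K)\big)+2h^{1/30}\leq3\varepsilon_0 .
\end{equation}
So the continuous function $g\mapsto m(h)-m(g)$ takes no value in $(3\varepsilon_0,4\varepsilon_0]$ on $(0,h^K]$. At $g=h^K$ it is at most $\varepsilon_0$. Hence \eqref{eq:boot} holds for all $g\in(0,h^K]$, and we let $g\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
As an infimum of continuous functions, $m^*$ is upper semicontinuous. Being nonnegative, it is continuous at its zeros. Suppose that $m^*(J)=3\mu>0$. Take $h\leq\min\{h_0,1/a\}$ so small that $m(J,h)-m^*(J)<\varepsilon_0$. The hypotheses of Theorem~\ref{thm:criterion} then hold for all $J'\in\JJ(\alpha,a)$ close enough to $J$. By \eqref{eq:criterion},
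\[
\liminf_{J'\to J}m^*(J')\geq2m(J,h^K)-m(J,h)-2h^{1/30}.
\]
The right side tends to $m^*(J)$ as $h\downarrow0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
Take $\mu=1/4$, and work on a large torus with the couplings $\beta J\in\JJ(\alpha,\beta a)$, where $\beta$ is large. Let $r$ be the scale in $[\beta^{2/5},2\beta^{2/5})$, so that $\|\beta J\|\leq r^3$. We first show that
\begin{equation}\label{eq:lowT}
\rho(\Cas_r)\geq1-C_a\beta^{-1/5}\quad\text{whenever }F(\rho)\leq2 .
\end{equation}
For $x\neq y$ put $E_{xy}=\rho(1-\sigma_x\cdot\sigma_y)\geq0$. Bound $\tr e^{-H}$ below by the contribution of the all-up vector, and use $\Ent(\rho)\leq|\Lambda|\log(2s+1)$. This shows that the average of $E_{xy}$ over nearest-neighbor edges is at most $C_a/\beta$.

Represent each spin by the symmetric subspace of $2s$ spins $\frac12$, and distinguish one of these at each site. Then $E_{xy}=\rho((1-P_{xy})^2)$, where $P_{xy}$ exchanges the distinguished spins. Along a path from $x$ to $y$, write $P_{xy}$ as a product of edge transpositions, each used at most twice. The triangle inequality gives $E_{xy}^{1/2}\leq2\sum_eE_e^{1/2}$, summed over the edges of the path. In an $r$-block use the paths that change one coordinate after another. They have length at most $dr$, and each edge lies on at most $Cr^{d+1}$ of them. Since $\sigma_x\cdot\sigma_x\geq1$, the Cauchy--Schwarz inequality gives $1-\rho(\Cas_r)\leq C_ar^2/\beta$. This is \eqref{eq:lowT}.

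Fix a small $\varepsilon>0$, and let $\beta$ be large depending on $\varepsilon$. Suppose that $g\in[\beta^{-2K},1]$ and $m(g)\geq1-\varepsilon$. Proposition~\ref{prop:I}, with $N=5K$ and $\Delta=\varepsilon$, gives $v_r\leq C\varepsilon$ on $[g,1]$. Since $m^2+\theta(1-m)\leq1$ for $m\in[0,1]$, \eqref{eq:lowT} shows that all fields in $[g,1]$ are $C\varepsilon$-rigid. Proposition~\ref{prop:III} gives $\delta(g')\leq C\varepsilon^{1/2}$ whenever $g\leq g'\leq r^{-2}$. A second use of Proposition~\ref{prop:I} yields $v_r(g)\leq C\varepsilon^{4/3}$. By \eqref{eq:F}, \eqref{eq:cas} and \eqref{eq:lowT}, we conclude that $m(g)\geq1-\varepsilon/2$.

At $g=1$ Proposition~\ref{prop:I} applies with $\Delta=r^{-1/30}$, so $m(1)\geq1-\varepsilon/2$ for the same reason. By continuity in $g$, it follows that $m(\beta^{-2K})\geq1-\varepsilon$. Thus $m(\beta J,\beta^{-2K})\to1$ as $\beta\to\infty$. Theorem~\ref{thm:criterion}, with $h=\beta^{-2}$, finishes the proof.
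\end{proof}

The last assertion of Theorem~\ref{thm:main} follows, because $\beta J$ stays in a single class $\JJ(\alpha,a')$ when $\beta$ ranges over a compact subset of $(0,\infty)$.

\section{Consequences of the Lee--Yang theorem}\label{sec:LY}

For a unit vector $n\in\R^3$ and a complex field $b=(b_x)$, set
\[
\Gamma_n=\{w\in\C^3:n\cdot\Re w>|n\times\Im w|\},\qquad T(b)=\exp\Big(-H+\sum_xb_x\cdot\sigma_x\Big).
\]

\begin{lemma}[Lee--Yang]\label{lem:LY}
Let $H$ have arbitrary nonnegative pair couplings, and let $B$ be a block.
\begin{itemize}
\item[(i)] If all $b_x\in\Gamma_n$ and $\tau\geq0$, then $\tr(T(b)e^{\tau n\cdot\sigma_B})\neq0$, and for every $x$,
\[
\Re\,\frac{\tr(T(b)e^{\tau n\cdot\sigma_B}\,n\cdot\sigma_x)}{\tr(T(b)e^{\tau n\cdot\sigma_B})}\geq0 .
\]
\item[(ii)] If all $b_x$ are real and orthogonal to $n$, then $\tr(T(b)e^{w\cdot\sigma_B})\neq0$ for all $w\in\Gamma_n$.
\end{itemize}
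\end{lemma}

The proof is in the appendix. We combine (i) with Carath\'eodory's inequality: if $\phi$ is analytic on $|z|<R$, $\Re\phi\geq0$ and $\phi(0)\in[0,1]$, then its $j$th Taylor coefficient has modulus at most $2R^{-j}$.

\begin{lemma}\label{lem:bounded}
If $h>0$ and $\max_x|b_x-he_3|\leq h/4$, then $\tr T(b)\neq0$ and $|\tr(T(b)\sigma_x)/\tr T(b)|\leq C$. Consequently, for real $f$ with $|f_x|\leq2$ and for $0\leq\eta\leq1/16$,
\begin{equation}\label{eq:taylor}
p\big[h\av_x(Z_x+\eta f_xY_x)\big]\leq p(h)+\tfrac12h^2\eta^2\av_xf_x(G_h*f)_x+Ch\eta^4 .
\end{equation}
\end{lemma}

\begin{proof}
If $n_3\geq4/5$ and $|z|<2$, then $he_3+z(b_x-he_3)\in\Gamma_n$, because $4/5>\sqrt2/2$. By Lemma~\ref{lem:LY}(i) and Carath\'eodory's inequality, the component of the magnetization along $n$ has modulus at most $3$ at $z=1$. Use three fixed linearly independent choices of $n$.

The left side of \eqref{eq:taylor} is therefore analytic in $|\eta|\leq1/8$, with derivative bounded by $Ch$. It is even in $\eta$, by a rotation through $\pi$ about $e_3$. Cauchy's estimates give \eqref{eq:taylor}.
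\end{proof}

\begin{lemma}\label{lem:gauss}
Let $\rho$ be the Gibbs state in a real field with all $b_x$ orthogonal to $e_2$. Let $B$ be a block and $u=\rho(Y_B^2)$. Then $\rho(Y_B)=0$, and the variances of $X_B$ and $Z_B$ are at most $u$. For a unit vector $n$, the operator $W=n\cdot\sigma_B-\rho(n\cdot\sigma_B)$ satisfies
\[
\rho(W^2)\geq n_2^2u,\qquad\rho(W^4)\leq Cu^2,\qquad\rho(e^{\tau W})\leq e^{C\tau^2u}\quad(\tau\in\R).
\]
\end{lemma}

\begin{proof}
Let $n'$ be a unit vector orthogonal to $e_2$, and let $E=n'\cdot\sigma_B-\rho(n'\cdot\sigma_B)$. The density matrix is real and symmetric, so $\rho(Y_B)=\rho(Y_BE+EY_B)=0$. For a suitable $n'$ we have $W=n_2Y_B+(1-n_2^2)^{1/2}E$. This gives the lower bound on $\rho(W^2)$.

For $t\in(-1,1)$ consider $\phi(z)=\rho(e^{z(iY_B+tE)})$. It is entire of exponential type, with $\phi(0)=1$ and $\phi'(0)=0$. If $\Im z\neq0$, then $z(ie_2+tn')$ belongs to $\Gamma_{e_2}$ or to $\Gamma_{-e_2}$. So the zeros $z_j$ of $\phi$ are real, by Lemma~\ref{lem:LY}(ii). Hadamard's factorization gives
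\[
\phi(z)=\prod_j(1-z/z_j)e^{z/z_j},\qquad0\leq\sum_jz_j^{-2}=-\phi''(0)=u-t^2\rho(E^2).
\]
Letting $t\to1$ shows that $\rho(E^2)\leq u$.

Since $|(1-z)e^z|\leq e^{|z|^2/2}$, we also have $|\phi(z)|\leq e^{u|z|^2/2}$. By Cauchy's estimate, the polynomial $t\mapsto\rho((iY_B+tE)^j)/j!$ is bounded by $(eu/j)^{j/2}$ on $[-1,1]$. For a polynomial of degree at most $j$, the sum of the moduli of the coefficients is at most $C^j$ times its maximum on $[-1,1]$. Hence $|\rho(W^j)|/j!\leq(Cu/j)^{j/2}$ for $j\geq2$. Take $j=4$ for the second bound, and sum the exponential series for the third.
\end{proof}

Taking $\rho=\omega_h$ proves \eqref{eq:cas}. We also need two standard sum rules.

\begin{lemma}\label{lem:sum}
For $0<h\leq1$ we have $0\leq\nu_h(k)\leq m(h)$, and
\begin{equation}\label{eq:sum}
m(h)-\nu_h(2k)\leq4\big(m(h)-\nu_h(k)\big),\qquad v_r(h)\leq\frac2{hr^d}.
\end{equation}
\end{lemma}

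\begin{proof}
The matrices $X_x$ and $e^{t(-H+h\sum Z_x)}$, $t\geq0$, have nonnegative entries, and $\omega_h(X_x)=0$. So $G_h(x)\geq0$ by Duhamel's formula, and $\omega_h(X_xX_y)\geq0$. Convexity of the pressure gives $\nu_h\geq0$. The pressure in the uniform field $(t,0,h)$ is $p(\sqrt{h^2+t^2})$, so $\nu_h(0)=m(h)$. The assertions about $\nu_h$ now follow from $0\leq1-\cos2\varphi\leq4(1-\cos\varphi)$.

The total raising and lowering operators satisfy $\omega_h(S^-S^+)=e^{-h/s}\omega_h(S^+S^-)$. Together with $[S^+,S^-]=2S^{(3)}$, this gives
\[
\sum_y\omega_h(X_xX_y)=\frac{m(h)}{2s}\coth\frac h{2s}\leq\frac2h .
\]
As $v_r(h)=\omega_h(X_B^2)$, the last bound follows.
\end{proof}

\section{Proof of Key Step I: Transverse fluctuations}\label{sec:I}

We measure the block spins weakly and then apply a transverse field that matches the outcome. If the fluctuations were large, this would gain more free energy than \eqref{eq:taylor} allows.

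\begin{proof}[Proof of Proposition \ref{prop:I}]
Constants in this proof may depend on $N$. Put $v=v_r(h)$. We may assume that $\Delta\leq1$, that $r$ is large, and that $v\geq4r^{-1/20}$. Otherwise the conclusion follows from $v\leq1$ and $\Delta\geq r^{-1/30}$.

\emph{Choice of a scale.} Let $r_0=r$, and let $r_{i+1}$ be the largest power of two not exceeding $r_i^{36/35}$. Stop at the first index $n$ with $r_n^{-50/17}\leq h$. Then $n\leq C$ and $r_n\leq L$. By \eqref{eq:sum} and $d\geq3$, we have $v_{r_n}(h)\leq2r^{-1/17}\leq v/2$. So $n\geq1$, and for some $i<n$ the scales $R=r_i$ and $R'=r_{i+1}$ satisfy $v_R(h)-v_{R'}(h)\geq cv$. Put $g=R^{-20/7}$. Then
\begin{equation}\label{eq:scales}
h\leq g\leq r^{-2},\qquad h/g\leq R^{-1/12},\qquad R^{-3}/g=R^{-1/7},\qquad R'g^{3/8}\leq R^{-3/70}.
\end{equation}

For an $R$-block $B$ contained in the $R'$-block $B'$, let $D_B=Y_B-Y_{B'}$. These operators commute, and $\av_B\omega_h(D_B^2)=v_R(h)-v_{R'}(h)\geq cv$. The same identity for other scales shows that $v_r(h)$ is nonincreasing in $r$. So Lemma~\ref{lem:gauss} gives $\omega_h(D_B^4)\leq Cv^2$. Take $\lambda=c_1v^{-1/2}$ with a small constant $c_1\leq1$. From $t\sin t\geq t^2-t^4/6$ we obtain
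\begin{equation}\label{eq:gain}
\av_B\omega_h(D_B\sin\lambda D_B)\geq c\sqrt v .
\end{equation}

\emph{The measurement.} For a family $\xi=(\xi_B)$ of signs define
\[
A_\xi=\prod_B\frac{\cos(\lambda D_B/2)+\xi_B\sin(\lambda D_B/2)}{\sqrt2},\qquad\text{so that}\qquad A_\xi^2=\prod_B\frac{1+\xi_B\sin\lambda D_B}2 .
\]
Identifying states with density matrices, write $A_\xi\omega_hA_\xi=\pi_\xi\rho_\xi$, where $\pi$ is a probability distribution and the $\rho_\xi$ are states. Expanding one block at a time gives
\[
\bar\rho:=\sum_\xi\pi_\xi\rho_\xi=\av_\zeta U_\zeta\omega_hU_\zeta^*,\qquad U_\zeta=\exp\Big(\frac{i\lambda}2\sum_B\zeta_BD_B\Big),
\]
where $\zeta$ also runs over all families of signs. The standard upper and lower bounds on the entropy of a mixture give
\[
\sum_\xi\pi_\xi\Ent(\rho_\xi)\geq\Ent(\bar\rho)-|\Lambda|R^{-d}\log2\geq\Ent(\omega_h)-|\Lambda|R^{-d}\log2 .
\]
The unitary $U_\zeta$ rotates each spin about $e_2$ through an angle of size at most $C\lambda R^{-d}$, and this angle is odd in $\zeta$. The terms of first order therefore cancel in the average. So the expectations of $Z_x$ and of $\sigma_x\cdot\sigma_y$ in $\bar\rho$ differ from those in $\omega_h$ by at most $C\lambda^2R^{-2d}$. Using $\|J\|\leq R^3$, $\lambda^2\leq R^{1/20}$, \eqref{eq:F} and \eqref{eq:scales}, we get
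\begin{equation}\label{eq:cost}
\sum_\xi\pi_\xi F(\rho_\xi)\leq h+CR^{-3+1/20}\leq Cg\Delta,\qquad M(\bar\rho)\geq m(h)-C\Delta .
\end{equation}

\emph{The test field.} Regard $\xi$ as a function on $\Lambda$. Let $\mathsf E$ denote averaging over $R'$-blocks, and put $f=f^\xi=\xi-\mathsf E\xi$. Then $|f_x|\leq2$ and $\av_xf_xY_x=\av_B\xi_BD_B$. By the formula for $A_\xi^2$ and \eqref{eq:gain},
\begin{equation}\label{eq:gain2}
\sum_\xi\pi_\xi\,\rho_\xi\big(\av_xf^\xi_xY_x\big)\geq c\sqrt v .
\end{equation}
Let $\Pi$ be the projection in $\ell^2(\Lambda)$ onto the wave vectors $|k|<g^{3/8}$. Since $\mathsf Ef=0$, the Poincar\'e inequality on the $R'$-blocks gives
\[
\|\Pi f\|_2^2=\langle f,(1-\mathsf E)\Pi f\rangle\leq CR'\|f\|_2\|\nabla\Pi f\|_2\leq CR'g^{3/8}\|f\|_2\|\Pi f\|_2 .
\]
By \eqref{eq:scales}, $\|\Pi f\|_2^2\leq C\Delta\|f\|_2^2$. We have $\nu_g\leq1$ on the range of $\Pi$ and $\nu_g\leq\delta$ on its complement. Hence $g\av_xf_x(G_g*f)_x\leq C(\delta+\Delta)$.

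Apply \eqref{eq:var} to $\rho_\xi$ and $V=g\av_x(Z_x+\eta f_x^\xi Y_x)$, and bound $p[V]$ by \eqref{eq:taylor}. Average over $\xi$, and use \eqref{eq:cost}, \eqref{eq:gain2} and $p(g)\leq gm(g)\leq g(m(h)+\Delta)$. After division by $g$,
\[
c\eta\sqrt v\leq C\big(\Delta+(\delta+\Delta)\eta^2+\eta^4\big)\qquad(0\leq\eta\leq1/16).
\]
Choose $\eta=c_2\sqrt v/(\delta+\Delta+v^{1/3})$, with $c_2$ small. Then $\eta\leq c_2$, $(\delta+\Delta)\eta\leq c_2\sqrt v$ and $\eta^3\leq c_2^3\sqrt v$. The last two terms can be absorbed on the left, which leaves
\[
v\leq C(\delta+\Delta+v^{1/3})\Delta .
\]
In particular $v\leq C\Delta$. Inserting this on the right proves the proposition.
\end{proof}

\section{Proof of Key Step II: Rigidity}\label{sec:II}

We penalize long block spins. If $m$ decreased without transverse fluctuations, the penalized pressure would have an approximate kink at a positive field. The Lee--Yang theorem rules this out.

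\begin{proof}[Proof of Proposition \ref{prop:II}]
Let $P(h)=p[h\av_xZ_x-\gamma\Cas_r]$. Up to a constant, the penalty lowers the coupling between two sites of the same block by $2\gamma r^{-d}\leq a^{-1}r^{-\alpha}$. So all couplings remain nonnegative. By Lemma~\ref{lem:LY}(i), $P$ is analytic in $\Re h>0$, with $\Re P'\geq0$. On the positive axis $0\leq P'\leq1$. Hence $|P'|\leq C$ in the sector $|\arg h|<\pi/4$, by Carath\'eodory's inequality on the disc with center $|h|$ and radius $|h|$. Also $|P(0)|\leq3\gamma$.

Put $m=m(g)\in[\mu,1]$ and
\[
Q(t)=\gamma^{-1}P\big(\gamma(2m+t)\big)-m^2-tm .
\]
This function is analytic and bounded by $C$ on
$\Omega=\{t:|\arg(2m+t)|<\pi/4,\ 0<|2m+t|<4\}$.

The operator inequality $\Cas_r\geq\av_BZ_B^2\geq2m\av_xZ_x-m^2$ gives
\begin{equation}\label{eq:Qup}
Q(t)\leq\gamma^{-1}p(\gamma t)-tm\leq t\Delta\qquad(0\leq t\leq1).
\end{equation}
For every state $\rho$ and every real $t>-2m$, \eqref{eq:var} gives
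\begin{equation}\label{eq:Qlow}
Q(t)\geq(2m+t)M(\rho)-\rho(\Cas_r)-m^2-tm-F(\rho)/\gamma .
\end{equation}
Take $\rho=\omega_{g'}$, where $g\leq g'\leq\Delta^2\gamma$, and write $m'=m(g')$. By \eqref{eq:F}, \eqref{eq:cas} and $(m'-m)^2\leq\Delta^2$,
\begin{equation}\label{eq:Qlow2}
Q(t)\geq t(m'-m)-3v_r(g')-2\Delta^2 .
\end{equation}
The case $g'=g$, together with \eqref{eq:Qup}, shows that $|Q|\leq5\Delta$ on $[0,1]$. The two-constants theorem now gives
\begin{equation}\label{eq:two}
|Q(t)|\leq C\Delta^{w(t)}\qquad(t\in\Omega),
\end{equation}
where $w$ is the harmonic measure of $[0,1]$ in $\Omega\setminus[0,1]$, extended by $1$ on $[0,1]$. Uniformly in $m\in[\mu,1]$, we have $w(t)\to1$ as $t\to0$, by comparison with the disc $|t|<\mu/2$ slit along a radius. By Harnack's inequality we also have $w(\theta-2m)\geq c$.

Part (a) follows from \eqref{eq:Qlow} and \eqref{eq:two} at $t=\theta-2m$.

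For (b), choose $t_0=t_0(\mu,\kappa)\in(0,\mu/4)$ such that $w\geq1-\kappa/2$ for $|t|\leq2t_0$. By \eqref{eq:two} and Cauchy's estimate, $|Q''|\leq C_\kappa\Delta^{1-\kappa/2}$ on $[-t_0,t_0]$. For $0<t\leq t_0$, use \eqref{eq:Qlow2} at $t$ with the field $g'$, and at $-t$ with the field $g$. Since $Q(0)\leq0$ by \eqref{eq:Qup}, we obtain
\[
t(m'-m)-10\Delta^{1+\kappa}\leq Q(t)+Q(-t)-2Q(0)\leq C_\kappa t^2\Delta^{1-\kappa/2}.
\]
The choice $t=t_0\Delta^{3\kappa/4}$ proves (b).
\end{proof}

\section{Proof of Key Step III: A differential inequality for spin waves}\label{sec:III}

We may assume that $\varepsilon$ and $g$ are smaller than suitable constants, since $\delta(g)\leq1$. Fix an $\varepsilon$-rigid field $h\in[g,g^{1/100}]$, with its scale $r$, and a wave vector $k$. Put $f_x=\cos(k\cdot x)$, and let $\rho_t$ be the Gibbs state in the field
\[
b_x(t)=h\,(tf_x,\,0,\,1).
\]
The first lemma says that this tilt creates no fluctuations of order $t^2$.

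\begin{lemma}\label{lem:tilt}
For real $|t|\leq1/2$ and every $r$-block $B$, we have $\rho_t(Y_B^2)\leq C(\varepsilon+t^4)$.
\end{lemma}

\begin{proof}
Let $n=(0,\frac35,\frac45)$. For $\tau\geq0$ put
\[
\phi_\tau(t)=\partial_\tau\log\tr\big(T(b(t))e^{\tau n\cdot\sigma_B}\big).
\]
For complex $|t|<4/5$ all $b_x(t)$ lie in $\Gamma_n$. By Lemma~\ref{lem:LY}(i), $\phi_\tau$ is analytic there with nonnegative real part, and $\phi_\tau(0)\in[0,1]$. It is even in $t$. Indeed, a rotation through $\pi$ about $e_3$, followed by transposition, reverses $X$ and fixes $Y$, $Z$ and $H$. Carath\'eodory's inequality therefore gives
\[
|\phi_\tau(t)-\phi_\tau(0)|\leq Ct^2\qquad(-1/2\leq t\leq1/2),
\]
uniformly in $\tau$.

Let $W=n\cdot\sigma_B-\rho_t(n\cdot\sigma_B)$ and $\psi_t(\tau)=\log\rho_t(e^{\tau W})=\int_0^\tau(\phi_{\tau'}(t)-\phi_0(t))\,d\tau'$. By the last estimate and Lemma~\ref{lem:gauss} for $\rho_0=\omega_h$,
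\begin{equation}\label{eq:psi}
\psi_t(\tau)\leq\psi_0(\tau)+C\tau t^2\leq C(\tau^2\varepsilon+\tau t^2).
\end{equation}

Put $u=\rho_t(Y_B^2)$. Lemma~\ref{lem:gauss} gives $\rho_t(W^2)\geq cu$ and $\rho_t(W^4)\leq Cu^2$. For real $z$ we have $e^z\geq1+z+z^2/4-z^4/36$. So $\psi_t(\tau)\geq c\tau^2u$ as long as $\tau^2u$ is below a small constant. As $\psi_t$ is nondecreasing on $[0,\infty)$, it follows that $\psi_t(\tau)\geq c\min\{1,\tau^2u\}$ for all $\tau\geq0$. Take $\tau=c_3/(\varepsilon^{1/2}+t^2)$. If $c_3$ is small enough, comparison with \eqref{eq:psi} forces $\tau^2u\leq1$.
\end{proof}

Thus the mean block spin tilts while nearly keeping its length. This relates the transverse response to its derivative in $h$. Put
\[
m_+=m(g^{1/100}),\qquad\ell=\log(1/h),\qquad y_k(\ell)=\nu_h(k)/m_+\in[0,1].
\]

\begin{lemma}\label{lem:ode}
For $g\leq h\leq g^{1/100}$,
\begin{equation}\label{eq:ode}
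y_k'\leq-y_k+(1+10^{-4})\,y_k^2+C\varepsilon^{1/2}.
\end{equation}
If $|k|\geq\pi/2$, then also $y_k'\leq-\frac12y_k+C\varepsilon^{1/2}$.
\end{lemma}

\begin{proof}
Write $m=m(h)$ and $\nu=\nu_h(k)$. Let $\varphi=\av_xf_x^2\geq\frac12$ and $\varphi_r=\av_B(\av_{x\in B}f_x)^2\leq\varphi$. By Lemma~\ref{lem:bounded}, $\rho_t(\sigma_x)$ extends to a bounded analytic function on $|t|\leq1/4$. Its first component is odd in $t$ and its third is even. So, for $|t|\leq1/8$ and with uniform error terms,
\[
\rho_t(X_x)=t\nu f_x+O(|t|^3),\qquad\rho_t(Z_x)=m+O(t^2),
\]
and
\begin{equation}\label{eq:M}
m-M(\rho_t)=\tfrac12t^2\varphi\,(\nu-h\partial_h\nu)+O(t^4).
\end{equation}
To identify the coefficient in \eqref{eq:M}, note that the pressure in the field $(zf_x,0,h)$ has the quadratic term $\frac12z^2\varphi\,\nu_h(k)/h$. Differentiate in $h$ at fixed $z$, and then set $z=th$.

Lemmas~\ref{lem:gauss} and~\ref{lem:tilt} bound the variances of all three components of $\sigma_B$. Therefore
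\begin{align*}
\rho_t(\Cas_r)&\leq\av_B\big(\rho_t(X_B)^2+\rho_t(Z_B)^2\big)+C(\varepsilon+t^4)\\
&\leq t^2\nu^2\varphi_r+m^2-2m\big(m-M(\rho_t)\big)+C(\varepsilon+t^4).
\end{align*}
On the other hand $F(\rho_t)\leq2h$ by \eqref{eq:F}, so \eqref{eq:rigid} applies to $\rho_t$. Combine the two bounds, insert \eqref{eq:M}, and take $t=\varepsilon^{1/4}$. This gives
\[
(m-\theta/2)(\nu-h\partial_h\nu)\leq(\varphi_r/\varphi)\,\nu^2+C\varepsilon^{1/2}.
\]
Now $-h\partial_h=\partial_\ell$, and $m_+/(m-\theta/2)\leq1+10^{-4}$ for small $\varepsilon$. This proves \eqref{eq:ode}. If $|k|\geq\pi/2$, summing a geometric series gives $\varphi_r\leq2r^{-2}\leq2\varepsilon^2$, which proves the second assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:III}]
Put $\ell_*=\log(1/g)$, so that $\ell$ runs over $[\ell_*/100,\ell_*]$. We may assume that the error terms in Lemma~\ref{lem:ode} are at most $10^{-4}$. We record three facts.
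\begin{itemize}
\item[(1)] If $y_k\leq0.95$, then $y_k'\leq-0.04\,y_k+C\varepsilon^{1/2}$. In particular, the bound $y_k\leq0.95$ persists as $\ell$ increases.
\item[(2)] If $0.95\leq y_k\leq0.99$, then $(1-y_k)'\geq y_k(1-y_k)-2\cdot10^{-4}\geq0.9\,(1-y_k)$. Since $(\log5)/0.9<1.8$, the bound $y_k(\ell)\leq0.99$ implies $y_k(\ell+1.8)\leq0.95$.
\item[(3)] By \eqref{eq:sum}, $y_k\leq\frac34+\frac14y_{2k}$. So $y_{2k}(\ell)\leq0.95$ implies $y_k(\ell)\leq0.99$.
\end{itemize}
By the second assertion of Lemma~\ref{lem:ode}, $y_k(\ell_*/100+1)\leq0.95$ for $|k|\geq\pi/2$. Facts (1)--(3) and induction on $j\geq0$ now give
\[
y_k(\ell)\leq0.95\quad\text{whenever}\quad|k|\geq2^{-j}\pi/2\ \text{ and }\ \ell_*/100+1+1.8j\leq\ell\leq\ell_* .
\]
We have $0.98\,(\log2)/1.8>0.377>3/8$. So, for small $g$, the bound $y_k(0.99\,\ell_*)\leq0.95$ holds for all $|k|\geq g^{3/8}$. Integrating (1) over the remaining interval gives $y_k(\ell_*)\leq g^{0.0004}+C\varepsilon^{1/2}$ for these $k$, as required.
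\end{proof}

\appendix
\section{Proof of the Lee--Yang lemma}

We follow Asano's method \cite{Asano}. By rotation invariance take $n=e_3$. Replace each spin by $2s$ spins $\frac12$, so that $\sigma_x$ is the average of their Pauli vectors. Let $\Sigma$ be the projection onto the vectors that are symmetric at each site. The traces in Lemma~\ref{lem:LY} become traces on the larger space with $\Sigma$ inserted, and $\Sigma$ commutes with all $\sigma_x$.

The \emph{symbol} of an operator $A$ is the multi-affine polynomial
\[
A(z,z')=\Big(\bigotimes_i(1,z_i)\Big)\,A\,\Big(\bigotimes_i(1,z_i')\Big)^{\mathsf T}.
\]
Call $A$ \emph{good} if $A=0$, or if its symbol has no zero with all variables in the open unit disc. Limits of good operators are good, by Hurwitz's theorem.

Suppose that $a_0+a_1z+a_2z'+a_3zz'$ has no zero for $|z|,|z'|<1$. Setting $z=z'$ and considering the product of the roots gives $|a_3|\leq|a_0|$ and $a_0\neq0$. So $a_0+a_3u\neq0$ for $|u|<1$. Apply this to one pair of variables at a time. With $D(u)=\bigotimes_i\operatorname{diag}(1,u_i)$ and all $|u_i|<1$, we find, for good nonzero $A,A'$, that $AD(u)A'$ is good and
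\begin{equation}\label{eq:asano}
\tr(AD(u))\neq0 .
\end{equation}
Letting all $u_i\to1$ shows that products of good operators are good.

There are two basic examples. First, let $A$ be the scalar product of $w\in\overline{\Gamma_{e_3}}$ with one Pauli vector, and let $\tau_3=\operatorname{diag}(1,-1)$. Then
\[
\tau_3A+A^*\tau_3\geq2\big(\Re w_3-|e_3\times\Im w|\big)\geq0 .
\]
So $e^A$ preserves the set of vectors $(v_1,v_2)$ with $|v_1|>|v_2|$, and hence it is good.

Second, let $P$ exchange two spins, and let $t>0$. The symbol of $e^{tP}=\cosh t+P\sinh t$ can vanish in the polydisc only if
\[
\frac{(1+z_1z_1')(1+z_2z_2')}{(1+z_1z_2')(1+z_2z_1')}
\]
is negative. This is a cross ratio of $z_1,z_2,-1/z_1',-1/z_2'$. It is negative only if the four points lie on a circle or line, with the first two separating the last two. That is impossible, because the first two lie inside the unit disc and the last two lie outside. So $e^{tP}$ is good.

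The projection $\Sigma$ is a limit of products of operators $e^{t(P-1)}$. By the Trotter formula, $A=\Sigma\,T(b)e^{w\cdot\sigma_B}$ is therefore good whenever $w$ and all $b_x$ lie in $\overline{\Gamma_{e_3}}$. It is nonzero, so \eqref{eq:asano} applies.

Let all $u_i\to1$, and use Hurwitz's theorem in the variables $b_x\in\Gamma_{e_3}$ for (i), where $w=\tau e_3$, and in the variable $w\in\Gamma_{e_3}$ for (ii). The limits are positive for real arguments, so they have no zeros. This proves both non-vanishing statements.

In case (i) we may also keep one variable $u_i$ free. The same argument shows that $(1+M_i)+u_i(1-M_i)\neq0$ for $|u_i|<1$, where $M_i=\tr(A\tau_{3,i})/\tr A$ and $\tau_{3,i}$ is $\tau_3$ acting on spin $i$. Hence $\Re M_i\geq0$. Averaging over the $2s$ spins at $x$ completes the proof. \qed

\end{document}
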